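\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\ep}{\hfill\ensuremath{\Box}}

\title{Bulk limits of interlacing dynamics\\ with a growing number of levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gorin and Shkolnikov showed that block/push dynamics on Gelfand--Tsetlin patterns of a fixed size converge to Warren's process. We let the size $N$ grow as any power less than $1$ of the time $n$. For arbitrary i.i.d.\ driving random walks with more than two moments, we prove a local semicircle law and show that, around all but $o(N^2)$ particles, the dynamics agrees with Warren's process on the scale of individual gaps. The exponent $1$ is optimal.
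\end{abstract}

\section{Introduction}

A Gelfand--Tsetlin pattern with $N$ levels is a configuration of real particles $x_i^j$, $1\le i\le j\le N$, subject to
$$x_i^{j+1}\le x_i^j\le x_{i+1}^{j+1}.$$
Attach a driving process $X_i^j$ to each particle. In the \emph{interlacing dynamics} $\mathcal X$, a particle follows the increments of its driver, except that its neighbors on the level below block it or push it when the inequalities require this. Poisson drivers give the multilevel TASEP of \cite{BF}, Bernoulli walks give the dynamics behind domino shuffling \cite{N}, and Brownian motions give the process $W$ of Warren \cite{W}, which we start from $0$. These three examples are exactly solvable. For a general step distribution no formulas are available.

\smallskip

Gorin and Shkolnikov \cite[Theorem 1]{GS} proved that, for \emph{fixed} $N$, the diffusive limit of $\mathcal X$ is $W$ whenever the drivers have unit steps and converge to independent Brownian motions. Related multilevel diffusions were later studied in \cite{GS2}, \cite{AOW}. We ask how far this universality extends when $N$ grows with the time $n$, so that neighboring particles are at distance of order $\sqrt{n/N}$.

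\smallskip

Combining the Skorokhod map of \cite{GS} with the strong approximation of \cite{KMT}, one can couple $\mathcal X$ and $W$ with error $O(N\log n)$, provided that the steps have exponential moments. This is the method used in \cite{BM}, \cite{BS}, \cite{MZ} for last passage percolation in thin rectangles, that is, for the extreme particles, where it reaches $N=n^{3/7-o(1)}$. In the bulk it resolves the gaps only up to $N=n^{1/3-o(1)}$. The results known to us beyond this range concern special dynamics. Examples are the sine process asymptotics in \cite{BF}, \cite{GP}, and the hydrodynamic limits in \cite{LT}, \cite{LeT}, which use explicit stationary measures. Here we reach every exponent below $1$ for general drivers.

\smallskip

Fix $\gamma\in(0,1/10)$. Let the $X_i^j$ be independent copies of a process $X$ with $X(0)=0$, which is either a L\'evy process or a random walk with i.i.d.\ real steps made at integer times. Write $\mu$ and $\sigma^2>0$ for the mean and variance of $X(1)$. We take $\mathcal X(0)$ deterministic and assume
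\begin{equation}\label{hyp}
\ee|X(1)|^{2+\gamma}<\infty,\qquad n\ge N^{1+\gamma},\qquad \max_{i,j}|\mathcal X_i^j(0)|\le N^{-\gamma}\sqrt{nN}.
\end{equation}
Give the particle $x_i^j$ the \emph{label} $u=(a,b)=(i,j-i+1)$, and put
$$x_u(t)=\frac{\mathcal X_u(mt)-\mu mt}{\sigma\sqrt m},\qquad m=\lfloor n/N\rfloor,\qquad t_*=n/m\in[N,2N].$$
Thus $t_*$ corresponds to the original time $n$, and the gaps of $x(t_*)$ are of order one. Let
$$\mathcal B=\{(a,b):\ a,\,b,\,|a-b|\ge\gamma N,\ \ a+b\le(1-\gamma)N\}.$$

\begin{theorem}\label{main}
There is $c>0$ such that the following holds under \eqref{hyp} for all large $N$. Call a label $u$ \emph{good} if $x$ and $W$ can be coupled so that, with probability at least $1-N^{-c}$,
\begin{equation}\label{good}
\big|[x_v(t)-x_u(t_*)]-[W_v(t)-W_u(t_*)]\big|\le N^{-c}
\end{equation}
for all $|v-u|\le N^c$ and $t_*\le t\le t_*+N^c$. Then, in every square of side at least $N^\gamma$ contained in $\mathcal B$, the proportion of good labels is at least $1-N^{-c}$.
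\end{theorem}

On the way we obtain a local semicircle law, which involves no averaging. For $U=(a,b,t)$ write $x(U)=x_{a,b}(t)$, and define $\theta\in(0,\pi)$ and $h$ by
$$\frac a{a+b}=\int_{-2}^{2\cos\theta}\frac{\sqrt{4-y^2}}{2\pi}\,dy,\qquad h(U)=2\sqrt{t(a+b)}\,\cos\theta .$$

\begin{theorem}\label{local}
For every $\beta>0$ there is $c>0$ such that, under \eqref{hyp} and for large $N$, with probability at least $1-N^{-c}$ all $U,U'\in\mathcal B\times[N/2,3N]$ satisfy
$$|(x-h)(U)-(x-h)(U')|\le N^\beta+N^{-c}|U-U'|.$$
\end{theorem}

\begin{rmk}
The assumptions \eqref{hyp} persist when $\gamma$ is decreased. Hence the local statistics of $x$ and $W$ agree asymptotically around all but $o(N^2)$ labels. In particular, if $1\le i<j\le N$ are chosen uniformly at random, then
$$\frac{\sin\theta}{\pi\sigma}\sqrt{j/n}\,\big(\mathcal X_{i+1}^j(n)-\mathcal X_i^j(n)\big)$$
converges to the Gaudin--Mehta gap law of the sine process, because every bulk gap of the GUE does \cite{Tao}.
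\end{rmk}

\begin{rmk}
The range of exponents is optimal. If the drivers and the initial condition are integer valued and $N\le n\le CN$, then the gaps of $x$ lie in a lattice whose mesh is bounded below. The limiting gap law of $W$ is continuous, so no label of $\mathcal B$ is good.
\end{rmk}

The proof has two parts. Comparison with $W$ on small boxes shows that $x$ is an approximate viscosity solution of a Hamilton--Jacobi equation with a saddle-shaped Hamiltonian. We prove that such a function, if it is nearly flat on one scale, is nearly flat on a polynomially smaller scale. Finitely many repetitions give Theorem \ref{local}. This leaves an error so small that a short final time interval suffices to steer a Brownian system onto $x$ at a negligible entropy cost per particle. A transport inequality turns the entropy bound into a coupling of the gaps.

\smallskip

The scheme of a local law followed by a short relaxation comes from random matrix theory \cite{EY}, and a local law obtained by descending through scales underlies Aggarwal's work on lozenge tilings \cite{A}. We also borrow the monotone scheme argument and the doubling of variables from \cite{BaS1}, \cite{CL}, the multiplication of a solution by a factor close to $1$ from \cite{BaS2}, coupling by change of measure from \cite{ATW}, and the use of triangular maps in transport inequalities from \cite{Tal}, \cite{BKM}.

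\smallskip

One would like Theorem \ref{main}, with errors $o(1)$, to hold at \emph{every} bulk label and for all $N=o(n)$. We do not prove this. The entropy argument controls only most labels, and the descent through scales needs $n/N$ to be a power of $N$. Small squares on the line $a=b$ are excluded because the Hamiltonian degenerates there.

\smallskip

Section \ref{sec_def} defines the processes and collects known facts about $W$. Section \ref{sec_sk} contains estimates for $x$ and $W$. Theorems \ref{local} and \ref{main} are proved in Sections \ref{sec_local} and \ref{sec_limit}, respectively.

\section{Interlacing dynamics and Warren's process}\label{sec_def}

Throughout, $N$ is large, and $C,c$ are positive constants which do not depend on $N,n$ and may change from line to line. An event has \emph{overwhelming probability} if its complement has probability $O(N^{-k})$ for every $k$. We write $A\prec A'$, or $A=O_\prec(A')$ for $|A|\prec A'$, if for each $\xi>0$ the bound $A\le N^\xi A'$ holds with overwhelming probability, simultaneously for all values of the parameters involved. A point $U$ is \emph{in the bulk} if $U/N$ belongs to a fixed compact subset of $\{a,b>0,\ a\ne b,\ a+b<1,\ 0<t<4\}$. Constants may depend on this set, and we prove Theorem \ref{local} for any such set.

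\smallskip

Let $l\le r$ and $\psi$ be c\`adl\`ag functions, where $l=-\infty$ and $r=\infty$ are allowed. By \cite[Theorem 2.6]{BKR}, there is a unique c\`adl\`ag $\phi=\psi+\eta$ with $l\le\phi\le r$ such that
\begin{equation}\label{sk}
\eta(t)\ge\eta(s)\ \text{ if }\phi<r\text{ on }(s,t],\qquad \eta(t)\le\eta(s)\ \text{ if }\phi>l\text{ on }(s,t],
\end{equation}
and such that the same inequalities hold with $\eta(t-)$ in place of $\eta(s)$ if $\phi(t)<r(t)$ or $\phi(t)>l(t)$, respectively. Here $\eta(0-)=0$. Denote $\phi$ by $\Gamma(l,r,\psi)$. With $e_1=(1,0)$ and $e_2=(0,1)$, the interlacing dynamics with drivers $\psi_u$ is defined level by level through
$$x_u=\Gamma\big(x_{u-e_1},\,x_{u-e_2},\,x_u(0)+\psi_u\big),\qquad x_{0,b}=-\infty,\quad x_{a,0}=\infty.$$
For our rescaled process, $\psi_u(t)=(X_u(mt)-\mu mt)/(\sigma\sqrt m)$. The lattice dynamics of \cite[Section 3]{GS} takes this form after $j-i$ is added to $\mathcal X_i^j$. This shift does not affect our theorems.

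Interlacing means that $x_{a,b}$ is nondecreasing in $a$ and nonincreasing in $b$. A \emph{row} is a set of labels with fixed $b$, and a \emph{column} is one with fixed $a$. An \emph{edge} is a pair $\{u-e_i,u\}$, and $\gap_x$ denotes the distance between its two particles.

\bigskip

\noindent{\bf Properties of $W$.} By \cite[Section 4]{W}, each level of $W$ is a Dyson Brownian motion, and the law $\pi_t$ of $W(t)$ has density proportional to
\begin{equation}\label{density}
\prod_i e^{-(x_i^N)^2/2t}\prod_{i<k}(x_k^N-x_i^N)
\end{equation}
on the cone of patterns. This density is log-concave. Integrating out the levels below $j$ produces the factor $\prod_{i<k}(x_k^j-x_i^j)$.

The rigidity theorem \cite[Theorem 2.2]{EYY} places the $i$th eigenvalue of a $j\times j$ GUE matrix, normalized to $[-2,2]$, within $j^{\xi-2/3}\min(i,j+1-i)^{-1/3}$ of the corresponding semicircle quantile, except with probability smaller than any power of $j$. Consequently
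\begin{equation}\label{rigid}
|W(U)-h(U)|\prec\big(N/\min(a,b)\big)^{1/2}\qquad\text{for all labels and }t\le4N.
\end{equation}
For $j\le N^\xi$ one uses the Gaussian tail of the matrix norm instead. Uniformity in $t$ follows from Weyl's inequality on a polynomial grid of times.

Level $j$ of $W(t)$ is a determinantal projection process. In the bulk its intensity satisfies
\begin{equation}\label{intensity}
\rho_j(y)=\frac{\sqrt{4jt-y^2}}{2\pi t}+O(1/N),
\end{equation}
see \cite{GT}. For $f\ge0$, the expectation of $\prod_if(W_i^j(t))$ is the determinant of a nonnegative definite $j\times j$ matrix with trace $\int f\rho_j$. Therefore
\begin{equation}\label{det}
\ee\prod_if(W_i^j(t))\le\exp\int(f-1)\rho_j .
\end{equation}

\medskip

We next describe the equation solved by $h$. With $z=\sqrt{(a+b)/t}\,e^{\mathrm i\theta}$, differentiation gives
$$\nabla h=\Big(\frac{\theta}{\operatorname{Im}z},\ \frac{\theta-\pi}{\operatorname{Im}z},\ \operatorname{Re}z\Big).$$
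So $\nabla h$ is a submersion onto the surface $\{F=0\}$, where for $P_1>0>P_2$
$$F(P)=P_3-V(P_1,P_2),\qquad V(P_1,P_2)=\frac\pi{P_1-P_2}\cot\frac{\pi P_1}{P_1-P_2}.$$
Since $h$ is homogeneous of degree one, $U$ is normal to this surface at $\nabla h(U)$. Hence $\nabla F(\nabla h(U))=U/t$ has positive entries.

\begin{proposition}\label{normal}
Let $U_*$ be in the bulk and $P_*=\nabla h(U_*)$. There are linear coordinates $(y_1,y_2,t)$ on $\rr^3$, with dual coordinates $P=(q_1,q_2,\tau)$, in which $F(P_*+P)=\tau-H(q)$ and the following holds for $J(q)=q\cdot\nabla H(q)-H(q)$. Near the origin, the set $\Sigma=\{\tau=H(q),\ J(q)=0\}$ is the union of two smooth curves
$$\big(s,\,O(s^2),\,-g_1(s)\big),\qquad\big(O(s^2),\,s,\,-g_2(s)\big),\qquad g_i(s)=s^3+O(s^4),$$
and $\operatorname{dist}(P,\Sigma)\le C|J(q)|^{1/2}+|\tau-H(q)|$. All constants, including the norms of the coordinate change and of its inverse, are uniform in $U_*$.
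\end{proposition}

\begin{proof}
Along a line in the $(P_1,P_2)$-plane with parameter $s$, the difference $P_1-P_2$ gets multiplied by $1+ls$ and $\theta$ becomes $\theta+ks/(1+ls)$. Here $(k,l)$ are linear coordinates of the direction of the line. With $\alpha=\cot\theta$, the derivatives at $s=0$ satisfy
\begin{align*}
V''&=2\operatorname{Im}z\,\big[\alpha(1+\alpha^2)k^2+2(1+\alpha^2)kl+\alpha l^2\big],\\
V'''+3lV''&=-2\operatorname{Im}z\,(1+\alpha^2)\,k\,\big[k^2+3(\alpha k+l)^2\big].
\end{align*}
The form in the first bracket has determinant $-(1+\alpha^2)$, so it has two null directions. Since $a\ne b$, we have $\alpha\ne0$. Thus $k\neq0$, and so $V'''\ne0$, in both of them.

Absorb the linear part of $V$ into $\tau$, take the null directions as axes, and rescale them. This gives
$$H(q)=Aq_1q_2+q_1^3+q_2^3+q_1q_2\,O(|q|)+O(|q|^4),\qquad A\ne0.$$
The quadratic part of $J$ is also $Aq_1q_2$, and $J-H$ is the cubic part of $H$ up to $O(|q|^4)$. The Morse lemma for $J$ now yields all the claims, uniformly by compactness.
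\end{proof}

\section{Estimates from Skorokhod maps}\label{sec_sk}

The following deterministic bounds use only the Skorokhod problems at the labels concerned. They therefore also apply to dynamics defined on a set of labels with prescribed boundary trajectories. Terms with nonexistent labels are omitted.

\begin{proposition}\label{compare}
Let $x,y$ be interlacing dynamics with drivers $\psi,\psi'$, and let $I=[t,t']$. Fix a sign, and let $d_u$ and $d_u^0$ be the supremum over $I$ and the value at $t$ of $\pm(x_u-y_u)$. Let $g_i$ be the infimum over $I$ of $\gap_y\{u-e_i,u\}$. Then
\begin{align}
d_u&\le\max\{d_u^0,\ d_{u-e_1}-g_1,\ d_{u-e_2}-g_2\}+\operatorname{osc}_I(\psi_u-\psi_u'),\label{c1}\\
d_u&\le\max\{d_{u-e_1},d_{u-e_2}\}+\sup\nolimits_I(y_{u-e_2}-y_{u-e_1})\qquad(a,b\ge2).\label{c2}
\end{align}
Moreover, for $1\le k\le a$,
\begin{equation}\label{c3}
x_{a,b}(t')\le\max\Big\{\max_{0\le i<k}\big[x_{a-i,b}(t)+\Pi_{i+1}\big],\ \sup\nolimits_Ix_{a-k,b}+\Pi_k\Big\},
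\end{equation}
where
$$\Pi_i=\sup_{t\le t_i\le\dots\le t_0\le t'}\ \sum_{0\le l<i}\big[\psi_{a-l,b}(t_l)-\psi_{a-l,b}(t_{l+1})\big].$$
A symmetric lower bound holds along the column of $(a,b)$.
\end{proposition}

\begin{proof}
By the symmetry $x_{a,b}\mapsto-x_{b,a}$, it suffices to treat the plus sign and the upper bound. Let $K$ be the maximum in \eqref{c1}. At a time when $x_u-y_u>K$, we have $x_u>y_{u-e_1}+g_1+K\ge x_{u-e_1}$. We also have $y_u<y_{u-e_2}$. This is clear if $g_2>0$, and otherwise $y_u<x_{u-e_2}-K\le y_{u-e_2}$. By \eqref{sk}, the reflection terms cannot increase $x_u-y_u$ during an excursion above $K$, its initial jump included. This proves \eqref{c1}.

The bound \eqref{c2} follows from $x_u\le x_{u-e_2}$ and $y_u\ge y_{u-e_1}$. Finally, after its last contact with $x_{u-e_1}$, the particle $x_u$ rises by no more than its driver. Iterating this along the row gives \eqref{c3}.
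\end{proof}

In particular, $x_{a,b}(t')\le x_{a,b}(t)+\Pi_k$ whenever $x_{a-k,b}\le x_{a,b}(t)$ throughout $I$. Brownian motions satisfy $|B(t)-B(s)|\prec|t-s|^{1/2}+N^{-2}$ on $[0,4N]$. So for Brownian drivers the Cauchy--Schwarz inequality gives
\begin{equation}\label{blpp}
\Pi_i\prec\sqrt{i(t'-t)}+1/N.
\end{equation}

\subsection{Estimates for the prelimit process}

A \emph{cell} $(u,k)\in\zz^3$ consists of a label $u$ and the time interval $[k-1,k]$. A \emph{chain} is a sequence of distinct cells which is nondecreasing in all three coordinates.

Put $p=2+\gamma$. By Sakhanenko's theorem \cite{Sa}, independent centered variables $\xi_i$ can be coupled with independent centered Gaussians $\xi_i'$ of the same variances so that $\ee\max_k|\sum_{i\le k}(\xi_i-\xi_i')|^p\le C_p\sum_i\ee|\xi_i|^p$. Apply this to the $m$ steps in each cell, independently for different cells, and use Doob's inequality between the integer times. We obtain independent Brownian motions $B_u$ such that the errors
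$$D(u,k)=\operatorname{osc}_{[k-1,k]}(\psi_u-B_u)$$
are independent and satisfy $\ee D^p\le Cm^{-\gamma/2}\le\eps^p$, where $\eps=N^{-\gamma^2/6}$.

\begin{proposition}\label{chains}
\begin{enumerate}[1.]
\item Let $1\le\ell'\le\ell\le4N$ and $1\le g\le N$. Every chain in a box with sides at most $\ell,\ell,\ell'$ satisfies
$$\sum\min(D,g)\prec\eps\ell+\eps^{2/3}(g\ell^2\ell')^{1/3}+g.$$
\item With probability at least $1-N^{-c}$, we have $|x-h|\le N^{1-c}$ for all labels and all $t\le4N$.
\item Let $1\le s\le k\le N$. Take a time interval of length at most $s$ and a rectangle formed by at least $\log^2N$ rows of length $k$. The minimum of $\Pi_k$ over these rows is $O_\prec(\sqrt{ks}+\eps^{2/3}k+k^{2/p})$. The same holds for columns.
\end{enumerate}
\end{proposition}

\begin{proof}
1. The cells with $D\le\eps$ contribute at most $3\eps\ell$. For $s=2^i\eps\le g$ with $i\ge0$, we have $\pp(D>s)\le(\eps/s)^2$. The number of chains with $k\le3\ell$ cells is at most
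$$\binom{\ell+k}k^2\binom{\ell'+k}k\le\big(C\ell^2(\ell'+k)/k^3\big)^k.$$
Hence, with overwhelming probability, no chain has more than $C\eps\ell/s+C(\eps^2\ell^2\ell'/s^2)^{1/3}+\log^2N$ cells with $D>s$. Multiply by $2s$ and sum over $i$.

\smallskip

2. Drive $W$ by the $B_u$. By \eqref{c1} and \eqref{c2}, $|x-W|$ is at most the initial discrepancy $CN^{1-\gamma}$ plus a sum over a chain. Each term is the minimum of $D$ and the largest width $W_{u-e_2}-W_{u-e_1}$ in the cell.

For dyadic $\ell'\ge2$, the cells with $\ell'\le\min(a,b)<2\ell'$ lie in two boxes with sides $4N,4N,\ell'$. There the width is $O_\prec(\sqrt{N/\ell'})$, by \eqref{rigid} and the formula for $\nabla h$. By part 1, these cells contribute $O_\prec(\eps^{2/3}N+\sqrt N)$. With probability $1-O(\eps^p)$, all cells with $\min(a,b)=1$ have $D\le N^{2/p}$, and then they contribute $O_\prec(\eps^{2/3}N+N^{2/p})$. It remains to use \eqref{rigid}.

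\smallskip

3. A given row has a cell with $D>k^{2/p}$ with probability at most $3\eps^p$, independently of the other rows. So with overwhelming probability some row has none. In that row $\Pi_k$ exceeds its Brownian counterpart by at most a sum of $D$ over a chain. Apply \eqref{blpp} and part 1 with $\ell'=1$.
\end{proof}

From now on $x(U)$ may denote either $x_u(t)$ or $x_u(t-)$, so that suprema over compact sets are attained. The next statement says that $x$ is an approximate viscosity solution of $F(\nabla x)=0$.

\begin{proposition}\label{test}
Let $U_0$ be in the bulk, let $2\le\ell\le\sqrt N$ be an integer, and let $P$ be within a small constant distance of $\nabla h(U_0)$. If, for one choice of sign,
$$\pm\big[x(U)-x(U_0)-P\cdot(U-U_0)\big]\le C\qquad\text{for all }|U-U_0|_\infty\le2\ell,$$
then $\pm F(P)\prec\eps^{2/3}+1/\ell$. This holds simultaneously for all $U_0,\ell,P$.
\end{proposition}

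\begin{proof}
We treat the plus sign and may assume $F(P)>0$. Since $\nabla F$ has positive entries, $F(P-\nu(1,1,1))=0$ for some $\nu\ge cF(P)$. There is a point $U_1\in U_0+\zz^3$ in the bulk with $\nabla h(U_1)=P-\nu(1,1,1)+O(1/N)$.

Consider the cube of $\ell^3$ cells whose last cell contains $U_0$. Let $y(U)=W'(U+U_1-U_0)$, where $W'$ is a copy of $W$ whose drivers are chosen so that $y$ is driven by $B$ on this cube. Only polynomially many such copies are needed. By \eqref{rigid}, on the cube and its boundary $y$ is within $O_\prec(1)$ of an affine function with gradient $P-\nu(1,1,1)$. So on the three faces through which a chain can enter the cube,
$$x-y\le(x-y)(U_0)-\nu(\ell-1)+O_\prec(1).$$
Propagate this bound to $U_0$ by \eqref{c1}, \eqref{c2} and Proposition \ref{chains}.1 with $g=N^\xi$. We get $\nu(\ell-1)\prec1+\eps^{2/3}\ell$.
\end{proof}

\subsection{Estimates for the limiting process}

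In this subsection $G$ has law $\pi_t$, and $\Lambda$ is a square of labels with $\Lambda\times\{t\}$ in the bulk. Let $\partial\Lambda$ be the set of its outer neighbors. By \eqref{density}, given $G$ outside $\Lambda$, the restriction of $G$ to $\Lambda$ is uniform on a convex polytope $\mathcal P$.

\begin{proposition}\label{polytope}
Let $\Phi^\circ$ be an interlacing configuration on $\Lambda\cup\partial\Lambda$ with all gaps at least $c$, equal to $h(\cdot,t)$ on $\partial\Lambda$. There is a point $\Phi\in\mathcal P$, depending only on $G$ outside $\Lambda$, such that $|\Phi-\Phi^\circ|\prec1$ and $\Phi=\Phi^\circ$ except within distance $O_\prec(1)$ of $\partial\Lambda$.
\end{proposition}

\begin{proof}
Let $G^+_{a,b}$ be the minimum of $G_{a',b'}$ over $(a',b')\in\partial\Lambda$ with $a'\ge a$, $b'\le b$. Let $G^-_{a,b}$ be the maximum over those with $a'\le a$, $b'\ge b$. Minima and maxima preserve interlacing, so $\Phi=\min(G^+,\max(G^-,\Phi^\circ))$ lies in $\mathcal P$. By \eqref{rigid}, $\pm(G_u^\pm-\Phi_u^\circ)\ge c\operatorname{dist}(u,\partial\Lambda)-O_\prec(1)$, which gives both claims.
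\end{proof}

Our first application is a bound on the speed of propagation.

\begin{proposition}\label{speed}
Let $N^c\le S\le N^{1/4}$. With probability at least $1-1/N$, the following holds for all $u\in\mathcal B$ and $\zeta>0$. Suppose that, during $[t_*,t_*+S]$, a dynamics $y$ has the same drivers as $W$ on $\Lambda=\{|v-u|_\infty\le S^2\}$ and satisfies $|y-W|\le S^{3/2}$ on $\partial\Lambda$. If $|y-W|\le\zeta$ on $\Lambda$ at time $t_*$, then $|y_v-W_v|\le\zeta$ on $[t_*,t_*+S]$ for all $|v-u|_\infty\le S$.
\end{proposition}

\begin{proof}
Put $g=S^{-1/10}$ and $s=g^{1/5}$, and let $k$ be a large constant. Fix a path of $k$ edges in the bulk, each of which lowers the level. We first bound the probability that all its gaps in $G$ are at most $g$.

Apply Proposition \ref{polytope} with $\Phi^\circ=h$ to a square of side $\lfloor s^{-1/2}\rfloor$ centered at the path, and let $A\subset\mathcal P$ be our event. The set $A'=(1-s)A+s\Phi\subset\mathcal P$ has volume at least $c\operatorname{vol}A$. On $A'$, each of the $k$ gaps lies in a fixed interval of length $g$, and every edge touching the path has gap at least $cs$. By moving only the particles of the path, we can increase the $k$ gaps by arbitrary multiples of $2g$ not exceeding $cs/2k$, without leaving $\mathcal P$. These translates of $A'$ are disjoint. So the probability is at most $C_k(g/s)^k$ plus a negligible term, which is less than $N^{-5}$ for large $k$.

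Cut $[t_*,t_*+S]$ into at most $2S^{13/10}$ intervals of length at most $g^3$. By \eqref{rigid}, \eqref{c3} and \eqref{blpp}, bulk particles of $W$ move by $O_\prec(g^{3/2})$ in each interval. By a union bound, in every interval every path as above has an edge whose gap stays above $g/2$.

Now iterate \eqref{c1} backwards from $v$ over these intervals, using the gaps of $W$. The iteration ends either at time $t_*$, giving the bound $\zeta$, or on $\partial\Lambda$. In the second case it uses at least $S^2-S$ edges, and at least $(S^2-S)/k-2S^{13/10}$ of them subtract $g/2$ or more. The total subtracted exceeds $S^{3/2}$.
\end{proof}

Next we show that a small relative entropy per particle controls the gaps from one side.

\begin{proposition}\label{transport}
Let $\Lambda$ have side $R$, and let $\nu$ be a law on patterns with $\Ent(\nu\,|\,\pi_t)\le N^{-c_1}R^2$, where $0<c_1<1$. One can couple $y\sim\nu$ with $G$ so that, with probability at least $1-N^{-c}$,
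$$\sum_{\text{edges in }\Lambda}(\gap_G-\gap_y)_+\le N^{-c}R^2.$$
\end{proposition}

\begin{proof}
Replacing $\nu$ by $(1-1/N)\nu+\pi_t/N$, we may assume that $f=d\nu/d\pi_t$ is positive. Order the labels by decreasing level. Let $\mathcal T$ be the increasing triangular (Knothe) map from $\pi_t$ to $\nu$, which matches the successive conditional quantiles. Set $y=\mathcal T(G)$ and $\lambda_u=\partial_u\mathcal T_u$. In terms of densities, $\pi_t=(\nu\circ\mathcal T)\prod_u\lambda_u$ almost everywhere on the cone. The map $(\mathrm{id}+\mathcal T)/2$ is also increasing and triangular. A change of variables and log-concavity therefore give
$$1\ge\int\pi_t\Big(\frac{x+\mathcal Tx}2\Big)\prod_u\frac{1+\lambda_u}2\,dx\ge\ee\Big[f(y)^{-1/2}\prod_u\frac{1+\lambda_u}{2\sqrt{\lambda_u}}\Big].$$
By Jensen's inequality and $\log\frac{1+\lambda}{2\sqrt\lambda}\ge\frac18(1-\lambda)_+^3$, we obtain
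\begin{equation}\label{knothe}
\sum_u\ee(1-\lambda_u)_+^3\le4\Ent(\nu\,|\,\pi_t).
\end{equation}

Let $u\in\Lambda$ be on level $j$. As a function of its own coordinate, $\mathcal T_u$ maps $I=[G_{u+e_2},G_{u+e_1}]$ increasingly onto $[y_{u+e_2},y_{u+e_1}]$. So on both edges $\{u,u+e_i\}$,
\begin{equation}\label{holder}
\gap_G-\gap_y\le\int_I(1-\lambda_u)_+\le\Big(\int_I(1-\lambda_u)_+^3\varrho\Big)^{1/3}\Xi_u^{2/3},\qquad\Xi_u=\int_I\varrho^{-1/2}.
\end{equation}
Here $\varrho$ is the conditional density of $G_u$ given all other particles on the levels $\ge j$. The integral in parentheses has expectation $\ee(1-\lambda_u)_+^3$.

We claim that $\pp(\Xi_u>A)\le CN^\xi A^{-c}$ for $1\le A\le N$ and every $\xi>0$. Let $\mathsf P(z)=\prod_i(z-G_i^j)$. On $I$, the density $\varrho(x)$ is proportional to $|\mathsf P(x)|/|x-G_u|$, which lies between $|\mathsf P(x)|/|I|$ and $|\mathsf P(x+\mathrm i)|$. Since $|\mathsf P|^{1/2}$ is subharmonic, on the event $|I|\le L$ we have
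$$\varrho(x)^{-1/2}\le L\int_{|z-x|\le L+2}|\mathsf P(z)/\mathsf P(x)|^{1/2}\,d^2z .$$
For $1\le L\le\log N$ and deterministic $x,z$ as here, \eqref{det} gives
$$\log\ee|\mathsf P(z)/\mathsf P(x)|^{1/2}\le\int\Big(\Big|\frac{z-s}{x-s}\Big|^{1/2}-1\Big)\rho_j(s)\,ds\le CL .$$
Indeed, the range $|s-x|\le10L$ contributes $O(L)$. Outside it, the bracket equals $\operatorname{Re}(z-x)/(2(x-s))+O(L^2/(x-s)^2)$. For $10L\le|s-x|\le cN$ we have $\rho_j(s)=\rho_j(x)+O(|s-x|/N)$ by \eqref{intensity}, and the odd term integrates to zero against the constant $\rho_j(x)$. The remaining range has mass at most $N$.

By \eqref{rigid}, $I$ lies within $N^\xi$ of $h(u,t)$. On this event, $\Xi_u\mathbf 1_{|I|\le L}$ has expectation at most $N^\xi e^{CL}$. Applying \eqref{det} on level $j+1$ to indicators of complements of intervals gives $\pp(|I|>L)\le CN^\xi e^{-cL}$. The claim follows on taking $L=1+c\log A$.

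Finally, take $A=N^{c_1/4}$. By \eqref{knothe} and \eqref{holder}, the labels with $\Xi_u\le A$ contribute at most $CN^{-c_1/6}R^2$ in expectation. The others have expected number at most $CN^\xi A^{-c}R^2$, and each contributes at most $2|I|\prec1$. Markov's inequality completes the proof.
\end{proof}

\section{Local law}\label{sec_local}

We work in the coordinates of Proposition \ref{normal} and write
$$\|Y\|_r=r|y_1|+r|y_2|+r^3|t|\qquad\text{for }Y=(y_1,y_2,t).$$
A vector $P$ is a \emph{supergradient} of $f$ at $Y$ if $f(Y+Z)\le f(Y)+P\cdot Z+o(|Z|)$. We will see that a regularized modulus of continuity of $x$ has its supergradients near $\Sigma$. The following proposition shows how restrictive this is.

\begin{proposition}\label{curves}
Let $r$ be small, $\delta>0$ and $0<\zeta\le r^4$. Let $f$ be continuous on $\rr^3$ with $0\le f(Y)\le\delta+\|Y\|_r$. Suppose that every supergradient $P$ of $f$ with $|P|\le20r$, at a point with $\|Y\|_r\le3\delta$, is within $\zeta$ of $\Sigma$. Then, for all $Y$,
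$$f(Y)\le\max_{|Z|\le10\zeta\delta/r^6}f(Z)+\|Y\|_{20r}.$$
\end{proposition}

\begin{proof}
Abbreviate $\|\cdot\|=\|\cdot\|_r$ and set
$$M(Y)=\max_{Y'}\big\{f(Y')-10r|y_1'-y_1|-10r|y_2'-y_2|-2000r^3|t'-t|\big\}.$$
Then $M$ is Lipschitz, $0\le M(Y)\le\delta+\|Y\|$, and a maximizer obeys $9\|Y'-Y\|\le\delta+\|Y\|$. A supergradient of $M$ at $Y$ has $|q_i|\le10r$ and $|\tau|\le2000r^3$, and it is a supergradient of $f$ at $Y'$. So it is within $\zeta$ of $\Sigma$ if $\|Y\|\le2\delta$. In particular $|\partial_tM|\le1001r^3$ almost everywhere on this set.

Put $s=9r$, $g=g_1$, $E=(g'(s),0,1)$ and $k=sg'(s)-g(s)=(1458+O(r))r^3$. Every point $P\in\Sigma$ with parameter $|s'|\le10r+\zeta$ has $E\cdot P\le k$. On the first curve with $s'\ge0$ this is the convexity of $g$, and in all other cases $E\cdot P\le(1000+O(r))r^3$. Hence $M$ grows at rate at most $k+2\zeta$ in the direction $E$ on $\{\|Y\|\le2\delta\}$.

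Fix $\|Y\|\le\delta$. For small $\nu>0$, maximize $M(Y+Z)-\Psi(Z)$ over $Z=(z_1,z_2,t)$ with $t>0$ and $z_1\ge g'(s)t$, where
\begin{align*}
\Psi(Z)&=sz_1-(g(s)+3\zeta)t+z_2^2/\nu+\nu/t\\
&=s(z_1-g'(s)t)+(k-3\zeta)t+z_2^2/\nu+\nu/t .
\end{align*}
Since $g'(s)=(243+O(r))r^2$, we have $\Psi\ge5\|Z\|+\nu/t-O(\nu)$. The choice $Z=\sqrt\nu E$ gives a value of at least $-o(1)$ as $\nu\to0$. Thus the maximum is attained, at a point with $\|Z\|<\delta$.

If $z_1>g'(s)t$ at that point, then $\nabla\Psi$ is a supergradient of $M$ with $q_1=s$ and $\tau<-g(s)-3\zeta$. Such a vector is not within $\zeta$ of $\Sigma$. Therefore $Z=tE+(0,z_2,0)$, and the maximum is at most $M(Y)+5\zeta t+O(\nu)$, with $t\le\delta/r^3$. Evaluating at $(z,0,t')$, and letting $\nu\to0$ and then $t'\to0$, we find for $z>0$
$$M(Y+(z,0,0))\le M(Y)+9r|z|+5\zeta\delta/r^3 .$$
The form of $\Sigma$ is preserved by $P\mapsto-P$ and by the exchange of $q_1$ and $q_2$. So the same bound holds for $z<0$, and in the direction $y_2$.

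Now let $Y'$ be a maximizer for $M(0)$. Moving from $0$ to $Y'$ one coordinate at a time,
\begin{align*}
10r(|y_1'|+|y_2'|)+2000r^3|t'|&\le M(Y')-M(0)\\
&\le9r(|y_1'|+|y_2'|)+1001r^3|t'|+10\zeta\delta/r^3 .
\end{align*}
Thus $|Y'|\le10\zeta\delta/r^6$. Finally, $f(Y)\le M(0)+\|Y\|_{20r}\le f(Y')+\|Y\|_{20r}$.
\end{proof}

\noindent\textit{Proof of Theorem \ref{local}.} We may assume $\beta<1/2$. Put $c_0=\min(\beta/10,\gamma^2/12)$. We work on the events of Propositions \ref{chains} and \ref{test}, on which the argument is deterministic. Fix $U_*$ in the bulk, let $Q(L)$ be the cube of half-side $L$ centered at $U_*$, and set
$$w(U)=x(U)-x(U_*)-P_*\cdot(U-U_*).$$
We abbreviate $F(P_*+P)$ to $F(P)$.

Let $N^\beta\le L\le N^{1-c}$ and $\omega=N^{-c'}$, where $c'>0$ is any constant that is small enough in terms of $\beta,\gamma$. Assume that
\begin{equation}\label{flat}
|w|\le\mathcal H:=\omega^{100}L\qquad\text{on }Q(L).
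\end{equation}

\noindent{\bf Claim.} Let $cL\le L'\le L$, $\omega\le r\le C\omega$ and $LN^{-c_0}\le\delta\le2\mathcal H$. If
\begin{equation}\label{excess}
w(U')-w(U)\le\delta+\|U'-U\|_r\qquad\text{for }U,U'\in Q(L'),
\end{equation}
then \eqref{excess} also holds with $(\omega\delta,20r,L'/4)$ in place of $(\delta,r,L')$.

\medskip

To prove the claim, set $\rho=\omega^8\delta$ and $\lambda=\omega^{48}\delta/\mathcal H$. Let $Y_0$ be the vector with original coordinates $(-\omega^3\delta,\omega^3\delta,0)$. Let $\chi$ be a smooth compactly supported function with $\chi(q,\tau)=J(q)$ near $0$. Let $\Theta\ge0$ be smooth, zero on $Q(L'/4)$ and at least $8\delta$ outside $Q(L'/2)$, with $|\nabla\Theta|\le C\delta/L$ and $|\nabla^2\Theta|\le C\delta/L^2$. Define $f(Y)$ as the positive part of the maximum over $U,U'\in Q(L')$ of
\begin{equation}\label{double}
w(U')-(1-\lambda\chi(Z))w(U)-\frac\rho2|Z|^2-\Theta(U),\qquad Z=\frac{U'-U-Y-Y_0}\rho .
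\end{equation}
By \eqref{excess}, this expression is at most $2\delta+\|Y\|_r-\rho|Z|^2/4-\Theta(U)$. So $f$ is continuous and $0\le f\le2\delta+\|\cdot\|_r$. If $\|Y\|_r\le6\delta$ and $f(Y)>0$, then a maximizing pair satisfies
\begin{equation}\label{pair}
U\in Q(L'/2),\qquad U'-U=Y+Y_0+O(\omega^4\delta)=o(L).
\end{equation}

\smallskip

\emph{The supergradients of $f$.} Let $P=(q,\tau)$ be a supergradient with $|P|\le20r$ at a point with $\|Y\|_r\le6\delta$. If $f(Y)=0$, then $P=0\in\Sigma$. Otherwise $P$ is the $Y$-gradient of \eqref{double} at a maximizing pair:
$$P=Z-\lambda w(U)\nabla\chi(Z)/\rho=Z+O(\omega^{40}).$$
Varying $U'$, we see that $w$ is touched from above at $U'$ by a smooth function with gradient $P$. Varying $U$ and dividing by $1-\lambda\chi(Z)$, we see that $w$ is touched from below at $U$ by a smooth function with gradient
$$\tilde P=\frac{P-\nabla\Theta(U)}{1-\lambda\chi(Z)}=P+\lambda J(q)P+O(\lambda\omega^{40}).$$
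Here we used $\lambda\le2\omega^{48}$ and $\delta/L=\lambda\omega^{52}$. As $\lambda\mathcal H\le\rho$, both functions have second derivatives $O(1/\rho)$ within distance $\rho$ of the touching points. Proposition \ref{test} with $\ell=\lfloor\sqrt\rho\rfloor\ge N^{\beta/4}$ gives
$$F(P)\le N^{-c_0},\qquad F(\tilde P)\ge-N^{-c_0},\qquad\text{where }N^{-c_0}\le\lambda\omega^{52}.$$
Since $|\tilde P-P|\le C\lambda$, this first shows $|F(P)|\le C\lambda$. Next, $P\cdot\nabla F(P)=F(P)-J(q)$, so
$$-2\lambda\omega^{52}\le F(\tilde P)-F(P)=-\lambda J(q)^2+O(\lambda\omega^{40}).$$
Thus $|J(q)|\le C\omega^{20}$, and $P$ is within $C\omega^{10}$ of $\Sigma$ by Proposition \ref{normal}. Proposition \ref{curves}, applied with $2\delta$, yields
\begin{equation}\label{fbound}
f(Y)\le\max_{|Y'|\le C\omega^4\delta}f(Y')+\|Y\|_{20r}.
\end{equation}

\smallskip

\emph{The values of $f$ near $0$.} Let $|Y'|\le C\omega^4\delta$ and $f(Y')>0$, with maximizing pair $U=(a,b,t)$, $U'=(a',b',t')$. By \eqref{pair}, both $a-a'$ and $b'-b$ exceed $\omega^3\delta/2$, while $|t'-t|\le C\omega^4\delta$.

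Suppose $t'\ge t$, and take $k=\lceil C\delta\rceil$ with $C$ large. By \eqref{excess}, in each row $b''\in[b,b']$ we have $x_{a-k,b''}\le x_{a,b''}(t)$ throughout $[t,t']$. Choose $b''$ by Proposition \ref{chains}.3. Since $c'$ is small, this row has $\Pi_k\prec\omega^2\delta$. Interlacing and \eqref{c3} give
$$x(U')\le x_{a,b''}(t')\le x_{a,b''}(t)+\Pi_k\le x(U)+\omega\delta/4 .$$
If $t'<t$, we use a column $a''\in[a',a]$ in the same way:
$$x(U)\ge x_{a'',b'}(t)\ge x_{a'',b'}(t')-\omega\delta/4\ge x(U')-\omega\delta/4 .$$
In both cases $f(Y')\le\omega\delta/4+C\omega^3\delta+C\lambda\mathcal H\le\omega\delta/2$.

For $U,U'\in Q(L'/4)$, taking $Z=0$ in \eqref{double} shows that $w(U')-w(U)\le f(U'-U-Y_0)$. Together with \eqref{fbound}, this proves the claim.

\medskip

Start from $(\delta,r,L')=(2\mathcal H,\omega,L)$, and apply the claim until $\delta<LN^{-c_0}$. This takes a bounded number of steps and gives $|w(U)|\le LN^{-c_0}+C\omega|U-U_*|$ on $Q(cL)$. Put $L_1=LN^{-c_0/2}$. Using \eqref{flat} outside $Q(cL)$, we get
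$$|w(U)|\le C\omega\max(L_1,|U-U_*|)\qquad\text{on }Q(L).$$
In particular \eqref{flat} holds for the pair $(L_1,\omega^{1/200})$, and we can repeat.

By Proposition \ref{chains}.2, with its constant $c$, and Taylor's formula, \eqref{flat} holds for $L=L_0=N^{1-c/2}$ and some $c'>0$. After at most $\lceil 2/c_0\rceil$ repetitions the scale drops below $N^\beta$. Hence $|w(U)|\le N^\beta+N^{-c''}|U-U_*|$ on $Q(L_0)$ for some $c''>0$. On this cube $h$ differs from its tangent plane at $U_*$ by at most $C|U-U_*|L_0/N$. Outside it, Proposition \ref{chains}.2 gives the required bound directly. \ep

\section{Coupling procedure}\label{sec_limit}

It remains to pass from the scale $N^\beta$ to individual gaps.

\bigskip

\noindent\textit{Proof of Theorem \ref{main}.} Set
$$T=\lfloor N^{\gamma^2/10^4}\rfloor,\quad R=T^{20},\quad\delta=T^{1/4},\quad t_0=\lfloor t_*\rfloor-T,\quad t_1=t_0+2T.$$
A square of side at least $N^\gamma$ can be tiled by squares of side $R$, up to a fraction $2RN^{-\gamma}$. So it suffices to treat $\Lambda=u_0+\{1,\dots,R\}^2\subset\mathcal B$. Let $\Lambda'$ and $\Lambda''$ be the concentric squares of sides $3R$ and $9R$. For $i,j\le R$ with $\min(i,j)\le0$, the label $u_0+(i,j)$ is said to have \emph{depth} $-\min(i,j)$. The \emph{layer} is the set of labels of depth at most $T^5$. The rest of the system acts on $\Lambda$ only through the labels of depth $0$.

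Let $\tilde x$ be the dynamics on $\Lambda\times[t_0,t_1]$ which starts from $x(t_0)$, has the boundary trajectories of $x$, and is driven by $B$. With probability at least $1-N^{-c}$, all cells of $\Lambda''\times[t_0,t_1]$ have $D\le R^{-2}$, and in the bulk
\begin{equation}\label{ll}
|(x-h)(U)-(x-h)(U')|\le\delta+s^2|U-U'| .
\end{equation}
Here $s=N^{-c}$, and we may assume $s\ge T^{-1/4}$. On this event \eqref{c1} gives
\begin{equation}\label{xtilde}
|\tilde x-x|\le1/T\qquad\text{on }\Lambda\times[t_0,t_1].
\end{equation}
Moreover, for $u\in\Lambda'$ and $t,t'\in[t_0,t_1]$ with $|t'-t|\le T^{-8}$,
\begin{equation}\label{modulus}
|x_u(t)-x_u(t_0)|\le\delta+C(t-t_0),\qquad|x_u(t')-x_u(t)|\le T^{-7/2}.
\end{equation}
The first bound follows from \eqref{ll}. The second follows from \eqref{ll}, \eqref{c3} with $k=\lceil C\delta\rceil$, and \eqref{blpp}, which give $\Pi_k\prec\delta^{1/2}T^{-4}+\delta R^{-2}$.

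Let $\mathcal F$ be generated by the increments of $\psi$ and $B$ in all cells except those of $\Lambda$ after time $t_0$. It determines $x(t_0)$ and the trajectories of all labels that have a depth. We condition on $\mathcal F$, assuming that \eqref{ll} holds at time $t_0$ and that \eqref{modulus} holds at depths up to $T^5+1$. Otherwise we use any coupling. After adding a constant to $x$ and $\tilde x$, we may assume $x=h$ at $(u_0,t_0)$.

We now build an auxiliary dynamics $y$ on all labels, which has small entropy with respect to $W$ and is close to $\tilde x$ at time $t_*$.

\medskip

\emph{Step 1: the initial condition.} By \eqref{ll}, the function $u\mapsto\min_{v\in\Lambda''}[(x-h)(v,t_0)+s^2|u-v|]$ is within $\delta$ of $(x-h)(\cdot,t_0)$ on $\Lambda''$, and it is $O(s^2R)$ there. Multiplying it by a cutoff, we get a $Cs^2$-Lipschitz function $\varphi$ which is supported in $\Lambda''$ and is within $\delta$ of $x-h$ on $\Lambda'$.

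The gaps of $\Phi^\circ=h(\cdot,t_0)+\varphi/s$ are bounded below on $\Lambda''\cup\partial\Lambda''$. Take an independent $G\sim\pi_{t_0}$, conditioned on \eqref{rigid} with a small $\xi$, and let $\Phi$ be given by Proposition \ref{polytope} for $\Lambda''$. Define
$$y(t_0)=(1-s)G+s\Phi\ \text{ on }\Lambda'',\qquad y(t_0)=G\ \text{ elsewhere}.$$
Given $G$ outside $\Lambda''$, this is a homothety of $\mathcal P$ into itself. So $y(t_0)$ has density at most $2(1-s)^{-81R^2}$ with respect to $\pi_{t_0}$. In the bulk, $y(t_0)=h+\varphi+O_\prec(1)$. On $\Lambda'$, its gaps are at least $cs$, and $|y(t_0)-x(t_0)|\le2\delta$.

\medskip

\emph{Step 2: the drivers outside $\Lambda$.} Outside $\Lambda$ and the layer, drive $y$ by fresh Brownian motions, conditioned on \eqref{blpp} with a small $\xi$. At a label of depth $T^5+1$ we have $y_{a-i,b}(t_0)\le y_{a,b}(t_0)-ci+O_\prec(1)$. This holds for $i\le cN$ by Step 1, and then for all $i<a$ by monotonicity. The column is treated in the same way. So \eqref{c3} with $k=a$, and its counterpart for columns, show that such a particle moves by $O_\prec(T)$ during $[t_0,t_1]$.

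At depths up to $T^5+1$, define target trajectories
$$z(t)=(1-\vartheta(t))\,x(t)+\vartheta(t)\,y(t_0),\qquad\vartheta(t)=\max(1-(t-t_0),\,T^{-2}).$$
Their gaps are always at least $csT^{-2}\ge4T^{-3}$. In the layer, drive $y_u$ by a fresh Brownian motion conditioned to stay within $T^{-3}$ of $z_u-z_u(t_0)$ on $[t_0,t_1]$. By \eqref{modulus}, the polygonal interpolation of $z_u$ with mesh $T^{-8}$ is within $2T^{-7/2}$ of $z_u$ and has slope at most $2T^{9/2}$. By the Cameron--Martin formula and the Brownian small ball estimate, each conditioning event has probability at least $\exp(-4T^{10}-CT^7)\ge\exp(-T^{11})$.

The process $z$ is an interlacing dynamics driven by its own increments, and $z(t_0)=y(t_0)$. Put $d_u=\sup_{[t_0,t_1]}|y_u-z_u|$. In the layer, \eqref{c1} with the gaps of $z$ gives
$$d_u\le\max\{2T^{-3},\ d_{u-e_1}-2T^{-3},\ d_{u-e_2}-2T^{-3}\}.$$
At depth $T^5+1$ we have $d_u\le T^{3/2}$, so $d_u\le2T^{-3}$ at depth $0$. By \eqref{modulus}, at depth $0$ we therefore have $|y-x|\le C\delta$ on $[t_0,t_0+1]$ and $|y-x|\le C/T$ on $[t_0+1,t_1]$.

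\medskip

\emph{Step 3: the drivers in $\Lambda$.} Put $\alpha=T^{-1}\log^2N$. For $u\in\Lambda$, drive $y_u$ by $B_u$, adding the drift $-\alpha(y_u-\tilde x_u)$ during $[t_0+1,t_*]$. The map $\Gamma$ is Lipschitz by \eqref{c1}, so Picard iteration solves these equations level by level. By \eqref{c1}, $|y-\tilde x|\le C\delta$ on $\Lambda$ at time $t_0+1$. We claim that
\begin{equation}\label{decay}
|y_u(t)-\tilde x_u(t)|\le\kappa(t):=C/T+C\delta e^{-\alpha(t-t_0-1)},\qquad t_0+1\le t\le t_* .
\end{equation}
This holds at depth $0$. If it holds at $u-e_1$ and $u-e_2$, then during an excursion of $|y_u-\tilde x_u|$ above $\kappa$ the reflection terms do not increase this distance, as in the proof of \eqref{c1}. The drift decreases it at rate at least $\alpha\kappa\ge-\kappa'$. So there is no such excursion, and \eqref{decay} follows by induction.

Now compare the joint law of $y(t_0)$ and the drivers of $y$ with the product of $\pi_{t_0}$ and Wiener measures. By the chain rule and Girsanov's theorem, the relative entropy is at most
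$$CsR^2+\big(\log2+3RT^5\cdot T^{11}\big)+\frac{R^2}2\int_{t_0+1}^{t_*}\alpha^2\kappa^2\,dt\le CsR^2,$$
where the three terms come from Steps 1, 2 and 3. The interlacing dynamics maps the product measure to $\pi_{t_*}$. Therefore the conditional law $\nu$ of $y(t_*)$ given $\mathcal F$ satisfies $\Ent(\nu\,|\,\pi_{t_*})\le CsR^2$.

\medskip

\emph{Step 4: the gaps at time $t_*$.} Couple $y(t_*)$ with $W(t_*)\sim\pi_{t_*}$ by Proposition \ref{transport}. By \eqref{xtilde} and \eqref{decay}, the configurations $x$, $\tilde x$ and $y$ agree up to $C/T$ on $\Lambda$ at time $t_*$.

The sum of all gaps in $\Lambda$ telescopes along rows and columns. By \eqref{ll} and \eqref{rigid}, its values for $x$ and for $W$ differ by $O(s^2R^2)$. So the one-sided bound of Proposition \ref{transport} becomes two-sided. With probability at least $1-N^{-c}$,
\begin{equation}\label{l1}
\sum_{\text{edges in }\Lambda}|\gap_{\tilde x(t_*)}-\gap_{W(t_*)}|\le\zeta^2R^2,
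\end{equation}
where $\zeta=N^{-c}\ge1/T$.

\medskip

\emph{Step 5: later times.} The configuration $W(t_*)$ is independent of the increments of $B_u$, $u\in\Lambda$, after time $t_*$. Continue $W$ with these increments in $\Lambda$ and with fresh Brownian motions elsewhere. Then $W$ has the correct law on $[t_*,\infty)$. Put $S=\lfloor\zeta^{-1/10}\rfloor$.

Call $u\in\Lambda$ \emph{regular} if it is at distance at least $T^2$ from $\partial\Lambda$ and, for every segment from $u-ke_i$ to $u$ in $\Lambda$, the terms of \eqref{l1} on that segment sum to at most $\zeta k$. By the one-dimensional Hardy--Littlewood maximal inequality, at most $C\zeta R^2$ labels are not regular.

At a regular label, \eqref{rigid} gives $\tilde x_{a-i,b}(t_*)\le\tilde x_{a,b}(t_*)-ci+O_\prec(1)$ up to the beginning of the row in $\Lambda$. The first particle of the row is at least $T^2-1$ labels away, and it moves by at most $CT$, by \eqref{xtilde} and \eqref{modulus}. The column is treated in the same way. Hence \eqref{c3} and \eqref{blpp} show that $\tilde x_u$ moves by $O_\prec(S)$ during $[t_*,t_*+S]$. So does $W_u$, by \eqref{rigid}.

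For all but $C\zeta S^4R^2\le C\zeta^{1/2}R^2$ labels $u\in\Lambda$, every label $v$ with $|v-u|_\infty\le S^2+1$ is regular. On such a square, the difference
$$[\tilde x_v(t)-\tilde x_u(t_*)]-[W_v(t)-W_u(t_*)]$$
is $O(\zeta S^2)$ at time $t_*$ and $O_\prec(S)$ on $[t_*,t_*+S]$. By Proposition \ref{speed}, it stays $O(\zeta S^2)=O(\zeta^{1/2})$ on the whole time interval for $|v-u|_\infty\le S$.

Together with \eqref{xtilde}, this shows that, with probability at least $1-N^{-c}$, the bound \eqref{good} holds for all but a fraction $N^{-c}$ of the labels $u\in\Lambda$. Markov's inequality gives the theorem, with a smaller $c$. \ep

\end{document}
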